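# An $n^{9/14+\varepsilon}$-approximation for directed weighted spanners and directed Steiner forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(n^{9/14+\varepsilon})$-approximation for the directed pairwise weighted spanner problem. Costs and lengths are arbitrary nonnegative rationals, and every distance bound is met exactly. The previous ratio was $\tilde O(n^{4/5+\varepsilon})$, for polynomially bounded integer lengths. Since $9/14<2/3$, the result also improves the $O(n^{2/3+\varepsilon})$ ratio for directed Steiner forest, the special case without distance bounds.

## 1. Introduction

An instance of **pairwise weighted spanner** consists of a simple digraph $G=(V,E)$ on $n$ vertices, edge costs $c_e\ge0$, edge lengths $\ell_e\ge0$, and $k$ demands $(s_i,t_i,\Delta_i)$ on distinct ordered pairs. An $s_i$–$t_i$ walk is *feasible* if its length is at most $\Delta_i$. An edge set *serves* demand $i$ if it contains a feasible walk. The goal is a minimum-cost edge set serving all demands. Without distance bounds, this is **directed Steiner forest** (DSF).

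### Previous results

Grigorescu, Kumar and Lin [GKL23] obtained the ratios $\tilde O(n^{4/5+\varepsilon})$ and $\tilde O(k^{1/2+\varepsilon})$ for positive integer lengths bounded by $\mathrm{poly}(n)$. Their extension to buy-at-bulk costs [GKL24] has the same exponents. For general rational lengths, it gives the bound in $k$ with slightly relaxed distance bounds. For unit costs and arbitrary lengths, Grigorescu, Lin and Quanrud [GLQ21] obtained $\tilde O(n^{4/5})$.

For DSF, Chekuri, Even, Gupta and Segev [CEGS11] gave $O(k^{1/2+\varepsilon})$, and Feldman, Kortsarz and Nutov [FKN12] gave $O(n^{4/5+\varepsilon})$. Berman, Bhattacharyya, Makarychev, Raskhodnikova and Yaroslavtsev [BBMRY13] improved the latter to $O(n^{2/3+\varepsilon})$. Recent work still lists this as the best bound in $n$ for general costs [CJ26, HLMT26].

### New result

**Theorem 1.** For every fixed $\varepsilon>0$, there is a randomized polynomial-time algorithm for pairwise weighted spanner with arbitrary nonnegative rational costs and lengths. It satisfies every distance bound and, with probability at least $1-1/n$, has cost
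$$O(n^{9/14+\varepsilon})\cdot\mathrm{OPT}.$$
In particular, DSF with general costs has an $O(n^{9/14+\varepsilon})$-approximation.

We do not improve the bounds in terms of $k$. Nor do we improve the smaller exponents known in two unit-cost cases: $3/5$ for spanners with unit lengths [CDKL20], and $4/7$ for DSF [AB18].

### Approach

Normalize the optimum to 1 and aim for ratio $\alpha$. The framework of [FKN12, BBMRY13] has three parts.

- Junction trees handle demands whose optimal paths cost more than $1/\alpha$.
- Hitting sets handle demands whose cheap paths span at least $W=n^2/\alpha^2$ vertices.
- LP rounding handles demands whose cheap paths span at most $\alpha$ vertices.

For $\alpha<n^{2/3}$, a gap of $r=W/\alpha$ remains.

We show that demands in this gap are rigid. Given a fractional solution, we either serve such a demand or forbid an edge set of small fractional weight. On the surviving paths, only few tuples of vertices can occur together in the middle portion, which we call the *core*. Multiplicative weights supplies a fractional solution for which many optimal paths survive.

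We then guess one heavily used optimal edge and explore two steps of the relation "can occur together on a core". For many demands, this confines the core to about $r^9$ vertices, where rounding applies. Setting $r^9=\alpha$ gives $\alpha=n^{9/14}$.

The exploration step, including its separate treatment of high-degree elements, is inspired by algorithms for densest subgraph, minimum union and red-blue set cover [BCCFV10, CDM17, CMV23]. The outer loop follows the round-or-cut idea [CFLP00].

## 2. Setup and tools

Logarithms are base 2. The notations $\tilde O$ and $\tilde\Omega$ hide polylogarithmic factors in $n$ and constants depending on $\varepsilon$. We write $x(S)=\sum_{e\in S}x_e$, and $\operatorname{dist}_F$ for distance within an edge set $F$.

Assume that $E$ serves all demands. Replace infinite distance bounds by $\ell(E)$. Adding isolated vertices increases $n$ by at most a constant factor and lets us assume
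$$n=r^{14},\qquad \alpha=r^9,\qquad W=r^{10},$$
where $r$ is a power of two exceeding a suitable constant. Thus $W=\alpha r$ and $n^2=\alpha^2W$.

If the zero-cost edges serve all demands, return them. Otherwise try polynomially many powers of two $B$, one of which satisfies $\mathrm{OPT}\le B<2\,\mathrm{OPT}$. Delete edges costing more than $B$, and replace $c_e$ by $\max\{c_e/(2B),1/(2n^2)\}$. At a constant-factor loss, we may therefore assume:

> All costs lie in $[1/(2n^2),1]$, and some solution $H$ has $c(H)\le1$.

For the analysis, fix a simple feasible path $P_i\subseteq H$ for every demand. Call $i$ *cheap* if $c(P_i)\le1/\alpha$. The *density* of an edge set is its cost divided by the number of demands it serves.

Each randomized subroutine below fails with probability at most $2^{-n}$ and is called $n^{O(1)}$ times per guess. We assume that none fails. A run that cannot finish returns the original edge set, and we keep the cheapest feasible output over all guesses.

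**Lemma 2 (greedy hitting sets [Chv79]).** Suppose we are given $n^{O(1)}$ sets, nonnegative element costs $c$, and $y\ge0$ with $y(S)\ge1$ for each set $S$. One can find in polynomial time a set of cost $O(\log n)\,c\cdot y$ that meets them all.

**Lemma 3 (stored walks; cf. [Has92]).** Given nonnegative costs and $L\ge0$, one can compute values $\delta(u,v)\in[0,\infty]$ such that:

- each finite $\delta(u,v)$ is the length of a stored $u$–$v$ walk of cost at most $2L$;
- $\delta(u,v)\le\ell(P)$ for every $u$–$v$ path $P$ of cost at most $L$.

*Proof.* For $L=0$, use shortest paths on zero-cost edges. Otherwise round costs down to multiples of $L/|V|$. Dynamic programming finds a shortest walk with at most $|V|$ edges and rounded cost at most $L$. Its true cost is at most $2L$. ∎

**Quantiles.** Consider finitely many items with values in $[0,\infty]$ and nonnegative weights. For $m>0$, their *$m$-quantile* is the least finite $\lambda$ such that the items of value at most $\lambda$ have weight at least $m$. It is $\infty$ if no such $\lambda$ exists. In either case, the items with value strictly below the quantile have weight less than $m$.

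**Lemma 4 (labels).** Consider a digraph, possibly with parallel arcs, with nonnegative arc lengths and weights, a source $s$, and a threshold $m>0$. One can compute labels $d(v)\in[0,\infty]$ with $d(s)=0$. For each $v\ne s$ with finite label, one also obtains a *recorded set* of arcs entering $v$, of weight at least $m$. These satisfy:

1. If $F$ meets every recorded set, then $\operatorname{dist}_F(s,v)\le d(v)$ for all $v$.
2. Call an arc $e=(u,v)$ a *shortcut* if $d(u)+\ell_e<d(v)$. The shortcuts entering any one vertex have weight less than $m$.

*Proof.* Proceed as in Dijkstra's algorithm, starting with $s$ settled. The tentative label of $v$ is the $m$-quantile of the values $d(u)+\ell_e$ over arcs $e=(u,v)$ with $u$ settled. Settle a vertex with the least finite tentative label, and record those of its arcs whose value is at most that label. Vertices never settled get label $\infty$.

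Part 1 follows by induction on the settling order. When a vertex is settled with label $\lambda$, all newly available arcs have value at least $\lambda$. Hence labels are nondecreasing in the settling order. The tail of every shortcut into $v$ is therefore settled before $d(v)$ is fixed, and the shortcut's value is below the quantile defining $d(v)$. This proves part 2. ∎

**Lemma 5 (multiplicative weights; cf. [AHK12]).** Suppose a procedure takes $x\in\mathbb Q_{\ge0}^E$ with $c\cdot x=1$ and returns at most $n^2$ sets $Z_i\subseteq E$. In polynomial time one can make $n^{O(1)}$ calls, at least one of which satisfies
$$\sum_i|Z_i\cap H|\le 2\sum_i x(Z_i)+\tfrac12 .$$

*Proof.* Let $N=2n^4$ and start with $w_e=1$. Call the procedure on $x_e=w_e/(c_e\,w(E))$. Put $z_e=|\{i:e\in Z_i\}|$, so $z_e/(Nc_e)\le1$. Multiply each $w_e$ by $1+z_e/(Nc_e)$, and repeat. Each update multiplies $w(E)$ by $1+z\cdot x/N$.

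Index the calls by $t$. Since $1+y\ge2^y$ on $[0,1]$,
$$2^{\sum_t z^t_e/(Nc_e)}\le w_e\le w(E)\le n^2\exp\Big(\sum_t z^t\cdot x^t/N\Big).$$
Thus $\sum_tz_e^t\le c_e\,(2N\log n+2\sum_tz^t\cdot x^t)$. Sum over $e\in H$ and average over $4N\log n$ calls. ∎

**Lemma 6 (hitting pairs).** Let $\xi\ge0$ be vertex weights and let $h,h'\ge1$. Suppose we are given $n^{O(1)}$ relations $\Gamma\subseteq V\times V$, each containing at least $hh'$ pairs. Suppose that within each relation, every first coordinate occurs at most $h'$ times and every second coordinate at most $h$ times. A randomized polynomial-time algorithm finds $A,B\subseteq V$ such that $A\times B$ meets every relation and
$$\xi(A)=\tilde O(\xi(V)/h),\qquad \xi(B)=\tilde O(\xi(V)/h').$$

*Proof.* Sample $A$ and $B$ independently at rates $1/h$ and $1/h'$. For $Y=|\Gamma\cap(A\times B)|$, we have $\mathbb EY\ge1$ and $\mathbb E[Y^2]\le(\mathbb EY)^2+3\,\mathbb EY$. Hence $\Pr[Y>0]\ge1/4$.

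Take the union of $O(\log n)$ independent samples. By a union bound and Markov's inequality, all requirements hold with constant probability. They can be checked, so we repeat if necessary. ∎

A *junction* is a nonempty set $Q$ of demands together with feasible walks for them through a common vertex. Its density is the cost of the union of the walks, divided by $|Q|$.

**Lemma 7 (junctions).** There is $\beta=O(n^{\varepsilon/2})$, with $\beta\ge1$, for which the following holds. Consider an instance with $O(n^2)$ vertices, at most $n^2$ demands, arbitrary nonnegative lengths, and costs in $\{0\}\cup[1/(2n^2),1]$. If it has a junction, a randomized polynomial-time algorithm finds an edge set whose density is at most $\beta$ times the minimum junction density.

For polynomially bounded integer lengths, see [CDKL20, GKL23]. Section 6 proves the lemma for arbitrary lengths.

## 3. Reduction to one round

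Sections 4 and 5 prove the following.

**Proposition 8.** Suppose we are given $k$ demands served by $H$, and $x\ge0$ with $c\cdot x=1$. In randomized polynomial time one can compute an edge set $F$ and sets $Z_i\subseteq E$ with $x(Z_i)\le1/16$, with this guarantee:

> If at least $k/4$ cheap demands have $P_i\cap Z_i=\emptyset$, then $F$ serves at least $k/8$ demands and $c(F)=\tilde O(\beta\alpha)$.

*Proof of Theorem 1.* It suffices to find an edge set of density $\tilde O(\beta\alpha/k)$ whenever $k$ demands remain. Repeatedly buying such a set and removing the served demands costs at most
$$\tilde O(\beta\alpha)\sum_{j\le n^2}1/j=O(n^{9/14+\varepsilon}).$$

If $k\le\alpha$, a single path $P_i$ is a junction of density at most $\alpha/k$. If at least $k/2$ demands are not cheap, then $\sum_ic(P_i)\ge k/(2\alpha)$. Since $c(H)\le1$, some edge then lies on at least $k/(2\alpha)$ of the paths, and these form a junction of density at most $2\alpha/k$. Lemma 7 handles both cases.

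Otherwise, apply Lemma 5 to the procedure of Proposition 8. In some call,
$$\sum_i|Z_i\cap H|\le k/8+1/2\le k/4.$$
At least $k/4$ cheap demands then have $P_i\cap Z_i=\emptyset$, so that call returns a set of the required density. The algorithm runs both methods and keeps the set of least density. ∎

## 4. Making the remaining demands rigid

Fix $x$ as in Proposition 8. Start with $F$ and all $Z_i$ empty. To *buy* an edge is to add it to $F$. A demand is *active* while $F$ does not serve it, and each step applies to the demands active at that time.

A demand is **good** if it is cheap and, at the end of this section, it is active and has $P_i\cap Z_i=\emptyset$. This notion is used only in the analysis.

Define vertex weights
$$\xi(v)=\frac1n+\sum_{e\text{ incident to }v}c_ex_e.$$
Then $\xi(V)\le3$ and $|A|\le n\,\xi(A)$ for all $A\subseteq V$. By Lemma 2, any $n^{O(1)}$ vertex sets of size at least $m$ can be hit by a set $A$ with
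$$\xi(A)=\tilde O(1/m),\qquad |A|=\tilde O(n/m).\tag{1}$$

### 4.1 Local sets

Apply Lemma 3 with $L=1/\alpha$, and let
$$V_i=\{v:\delta(s_i,v)+\delta(v,t_i)\le\Delta_i\}.$$
If $i$ is cheap, then $V(P_i)\subseteq V_i$.

Hit all sets $V_i$ of size at least $W$ with $\tilde O(n/W)$ vertices. Buy all stored walks to and from those vertices. This serves the corresponding demands at cost $\tilde O(n^2/(W\alpha))=\tilde O(\alpha)$. From now on, every active demand has $|V_i|<W$.

### 4.2 Cores

Apply Lemma 4 with weights $x$ and threshold $1/\alpha$, from $s_i$ in $G$ and from $t_i$ in the reversed graph. Call the labels $d_i^+$ and $d_i^-$. Buy a hitting set for all recorded sets, at cost $\tilde O(\alpha)$. Then
$$\operatorname{dist}_F(s_i,v)\le d_i^+(v),\qquad \operatorname{dist}_F(v,t_i)\le d_i^-(v).$$

An edge $e=(u,v)$ is a *bridge* for $i$ if $d_i^+(u)+\ell_e+d_i^-(v)\le\Delta_i$. Buying any bridge serves $i$. At cost $\tilde O(\alpha)$, hit the bridge sets of all demands whose bridges have weight at least $1/\alpha$. For every demand still active, add its bridges to $Z_i$.

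An *entry edge* for $i$ is an edge $e=(u,a)$ with $a\in V_i$ whose *value* $d_i^+(u)+\ell_e$ is less than $d_i^+(a)$. Let $f_i^p(a)$ be the $1/(\alpha p)$-quantile of the entry edges with head $a$, weighted by $x$. Lemma 4 gives $f_i^1(a)=\infty$.

The *level* of an entry edge is the least $p\in\{2,4,8,\dots,64r\}$ for which its value is at least $f_i^p(a)$. An edge of level $p$ has value below $f_i^{p/2}(a)$. Consequently,
$$\text{the level-$p$ entry edges with head $a$ have weight less than }2/(\alpha p).\tag{2}$$

Entry edges without a level have weight less than $1/(64W)$ per head, and hence less than $1/64$ in total. Add them to $Z_i$.

Symmetrically, an *exit edge* is an edge $e=(b,u)$ with $b\in V_i$ and value $\ell_e+d_i^-(u)<d_i^-(b)$. Define its level using the analogous quantiles $g_i^q(b)$. Add the exit edges without a level to $Z_i$. So far, $x(Z_i)\le1/32+1/\alpha$.

Now let $i$ be good, and write $P_i=v_0\dots v_h$. Let $y$ be the least index with $\ell(P_i[v_0,v_y])<d_i^+(v_y)$. Let $z$ be the greatest index with $\ell(P_i[v_z,v_h])<d_i^-(v_z)$. Both exist, because an active demand has $d_i^+(t_i)>\Delta_i$ and $d_i^-(s_i)>\Delta_i$. Clearly $y\ge1$ and $z\le h-1$. Also $y\le z$, since otherwise $(v_{y-1},v_y)$ would be a bridge.

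The **core** of $i$ is the path $C_i=P_i[v_y,v_z]$, possibly a single vertex. Write $a_i=v_y$ and $b_i=v_z$. The choice of $y$ and $z$ gives
$$\operatorname{dist}_F(s_i,v_{y-1})+\ell(P_i[v_{y-1},v_{z+1}])+\operatorname{dist}_F(v_{z+1},t_i)\le\Delta_i.\tag{3}$$

The edge before the core is an entry edge, and the edge after it is an exit edge. They have levels $p$ and $q$, since $P_i$ avoids $Z_i$. Call $(p,q)$ the **type** of $i$. The values of these two edges are at most the corresponding prefix and suffix lengths of $P_i$, so
$$f_i^p(a_i)+\ell(C_i)+g_i^q(b_i)\le\Delta_i.\tag{4}$$

### 4.3 Opening and blocking

We carry out Sections 4.4–4.6 for each of the $O(\log^2n)$ types. Fix a type $(p,q)$, and abbreviate $f_i=f_i^p$ and $g_i=g_i^q$. We view $V_i$ in two separate roles, as a set of *entrances* and as a set of *exits*.

**Opening** $A\subseteq V$ as entrances means ensuring that $\operatorname{dist}_F(s_i,a)\le f_i(a)$ for every active $i$ and every $a\in A\cap V_i$. Whenever $f_i(a)$ is finite, the entry edges into $a$ of value at most $f_i(a)$ have weight at least $1/(\alpha p)$. Hit these sets using Lemma 2 and the vector $\alpha p\,x$, restricted to edges entering $A$. Treat exits symmetrically. Opening entrances $A$ and exits $B$ thus costs
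$$\tilde O\big(\alpha p\,\xi(A)+\alpha q\,\xi(B)\big).\tag{5}$$

**Blocking** an entrance $a$ for $i$ means adding to $Z_i$ all level-$p$ entry edges with head $a$. Blocking an exit is symmetric. If $i$ is good and has the current type, then its entrance $a_i$ and exit $b_i$ are never blocked while this type is processed.

Let $\Lambda=C\log^3n$ for a sufficiently large constant $C$. A *batch* is a set of at most $\alpha p/\Lambda$ entrances or at most $\alpha q/\Lambda$ exits. By (2), blocking a batch increases $x(Z_i)$ by at most $2/\Lambda$.

Over all types, we will block $O(\log^3n)$ batches per demand. The choice of $C$ therefore ensures $x(Z_i)\le1/16$.

### 4.4 Short lists of possible subpaths

**Lemma 9.** Let $X\subseteq F$ and $\gamma\in\{1,4,16,\dots,r^2\}$. We can spend $\tilde O(\alpha)$, block $O(1)$ batches per demand, and compute the following for every demand $i$ that remains active: a set $\Pi_i\subseteq V_i^2$, and a set $K_i(v,v')\subseteq V_i$ for each $(v,v')\in\Pi_i$. They satisfy:

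1. $|\Pi_i|=\tilde O(\alpha r^3/(pq\gamma))$ and $|K_i(v,v')|=\tilde O(r)$. If $\gamma=r^2$, then $\Pi_i=\emptyset$.
2. Suppose $i$ is good, has type $(p,q)$, and satisfies $c(C_i\setminus X)\le1/(\alpha\gamma)$. For every subpath of $C_i$ from $v$ to $v'$, allowing $v=v'$, we have $(v,v')\in\Pi_i$, and all vertices of the subpath lie in $K_i(v,v')$.

*Proof.* Apply Lemma 3 with $L=1/(\alpha\gamma)$ and with the edges of $X$ free. In this proof, $\delta$ denotes the resulting values. Let $\delta_t(u,v)$ be the least length of a concatenation of $t$ stored walks from $u$ to $v$. For $t\le3$, buying such a concatenation costs $O(L)$.

**Step A: few vertices lie between an entrance and an exit.**

For $v\in V_i$, give each entrance $a$ the value $f_i(a)+\delta_2(a,v)$ and each exit $b$ the value $\delta_2(v,b)+g_i(b)$. Give them all weight 1. For $m\in\{1,2,4,\dots,W\}$, call $v$ *$m$-heavy* if the $mp$-quantile of the entrances and the $mq$-quantile of the exits sum to at most $\Delta_i$. No vertex is $W$-heavy, since $|V_i|<W$.

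For each $m$, we serve all demands having at least $W/m$ vertices that are $m$-heavy, as follows.

- By (1), hit their sets of $m$-heavy vertices with a set $R$ of size $\tilde O(nm/W)$. For each such demand, choose an $m$-heavy vertex in $R$.
- At this vertex, at least $mp$ entrances and $mq$ exits have value at most their respective quantiles. Hit these sets by $A$ and $B$, with $\xi(A)=\tilde O(1/(mp))$ and $\xi(B)=\tilde O(1/(mq))$.
- Open $A$ and $B$. Buy the $\delta_2$-walks from $A$ to $R$ and from $R$ to $B$.

This serves the demands in question. Opening costs $\tilde O(\alpha)$ by (5), and the walks cost $\tilde O(n^2L/W)=\tilde O(\alpha)$.

Consider a demand that remains active. Let $m(v)$ be the least $m$ for which $v$ is not $m$-heavy. Fewer than $W/m$ vertices have $m(v)=2m$, so
$$\sum_{v\in V_i}m(v)\le W(1+2\log W)\le2W\log n.$$

Let $v$ *mark* the entrances and exits whose values are strictly below their quantiles for $m(v)$. It marks fewer than $m(v)p$ entrances and fewer than $m(v)q$ exits. Block all entrances and exits that receive more than $2r\Lambda\log n$ marks. By the preceding bound, this is one batch of each.

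Suppose $f_i(a)+\delta_2(a,v)+\delta_2(v,b)+g_i(b)\le\Delta_i$. Then $v$ marks $a$ or $b$, because its two quantiles sum to more than $\Delta_i$. Hence, for any $a$ and $b$ not blocked in this step,
$$\big|\{v\in V_i: f_i(a)+\delta_2(a,v)+\delta_2(v,b)+g_i(b)\le\Delta_i\}\big|\le4r\Lambda\log n.\tag{6}$$

**Step B: each entrance is compatible with few exits.**

Consider the bipartite graph
$$\Gamma_i=\{(a,b)\in V_i^2:f_i(a)+\delta_3(a,b)+g_i(b)\le\Delta_i\}.$$
Put $h=\sqrt{W/\gamma}$, an integer in $[r^4,r^5]$. Choose a maximal subgraph $\Gamma_i'\subseteq\Gamma_i$ of maximum degree at most $h$.

Apply Lemma 6, with $h'=h$, to all graphs $\Gamma_i'$ having at least $h^2$ edges. Open the resulting sets $A$ and $B$, and buy all $\delta_3$-walks from $A$ to $B$. This serves the corresponding demands. Since $p,q\le64r\le h$, opening costs $\tilde O(\alpha)$. The walks cost $\tilde O(n^2L/h^2)=\tilde O(\alpha)$.

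For a demand that remains active, $|\Gamma_i'|<h^2$. Block the entrances and exits of degree $h$ in $\Gamma_i'$. There are fewer than $h\le r^5$ on each side, so each side is a batch. By maximality, every edge of $\Gamma_i$ with both ends unblocked belongs to $\Gamma_i'$. There are thus fewer than $W/\gamma$ such edges.

Next block every remaining entrance having more than
$$\theta=\frac{r\Lambda}{p\gamma}$$
unblocked neighbors. There are at most $W/(\gamma\theta)=\alpha p/\Lambda$ such entrances, so they form a batch.

**Step C: the lists.**

Define
$$\phi(v)=\min\{f_i(a)+\delta(a,v):a\text{ an unblocked entrance}\},$$
with $\min\emptyset=\infty$. For each unblocked exit $b$, let
$$Y(b)=\{v\in V_i:\phi(v)+\delta_2(v,b)+g_i(b)\le\Delta_i\}.$$

If $v\in Y(b)$, then $b$ is a neighbor in $\Gamma_i$ of an entrance attaining $\phi(v)$. So each $v$ lies in at most $\theta$ of these sets, and $\sum_b|Y(b)|\le W\theta$. Block the exits with $|Y(b)|>\theta r\Lambda/q$. They form a batch.

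Finally, define
$$\begin{aligned}
\psi(v')&=\min\{\delta(v',b)+g_i(b):b\text{ an unblocked exit}\},\\
\Pi_i&=\{(v,v')\in V_i^2:\phi(v)+\delta(v,v')+\psi(v')\le\Delta_i\},\\
K_i(v,v')&=\{w\in V_i:\phi(v)+\delta(v,w)+\delta(w,v')+\psi(v')\le\Delta_i\}.
\end{aligned}$$

Fix $v'$ with $\psi(v')$ finite, and let $b$ attain $\psi(v')$. Every $v$ with $(v,v')\in\Pi_i$ lies in $Y(b)$. Therefore
$$|\Pi_i|\le W\theta r\Lambda/q=\alpha r^3\Lambda^2/(pq\gamma).$$
If $\gamma=r^2$, then $\theta<1$. All sets $Y(b)$ are then empty, and so is $\Pi_i$.

For $(v,v')\in\Pi_i$, apply (6) to an entrance attaining $\phi(v)$ and an exit attaining $\psi(v')$. This gives $|K_i(v,v')|=\tilde O(r)$, completing part 1.

In part 2, $a_i$ and $b_i$ are unblocked. Every subpath of $C_i$ has length at least the $\delta$-value of its endpoints. Both conclusions now follow from (4). ∎

### 4.5 Buying popular edges

Let $J=\log r$ and $X_0=\emptyset$. For $j=0,\dots,J$, apply Lemma 9 with $X=X_j$ and $\gamma=4^j$, and construct $X_{j+1}$ as follows. Write
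$$\tau_j=pq\,4^j.$$

For $t\in\{3,4\}$, call a $t$-tuple of vertices *plausible* for an active demand $i$ if some reordering $(w_1,\dots,w_t)$ has $(w_1,w_t)\in\Pi_i$ and all other entries in $K_i(w_1,w_t)$. Repeated entries are allowed. There are $\tilde O(|\Pi_i|\,r^{t-2})$ plausible tuples. Define:

- $\mathcal A_{ij}$: the pairs of edges $(e,e')$ whose four endpoints form a plausible tuple;
- $\mathcal B_{ij}$: the edge–vertex pairs $(e,v)$ whose three vertices form a plausible tuple.

For inactive demands, both sets are empty. By Lemma 9,
$$|\mathcal A_{ij}|=\tilde O(\alpha r^5/\tau_j),\qquad|\mathcal B_{ij}|=\tilde O(\alpha r^4/\tau_j).$$

Count the occurrences of each edge:
$$M_j(e)=|\{(i,e'):(e,e')\in\mathcal A_{ij}\}|,\qquad M_j'(e)=|\{(i,v):(e,v)\in\mathcal B_{ij}\}|.$$
Buy every edge with $\alpha M_j(e)>c_eM_j(E)$ or $\alpha M_j'(e)>c_eM_j'(E)$. These edges cost at most $2\alpha$ in total. Add them to $X_j$ to obtain $X_{j+1}$. Every $e\notin X_{j+1}$ satisfies
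$$M_j(e)=\tilde O(kc_er^5/\tau_j),\qquad M_j'(e)=\tilde O(kc_er^4/\tau_j).\tag{7}$$

For a good demand of the current type, the inequality $c(C_i\setminus X_j)\le4^{-j}/\alpha$ holds at $j=0$. It fails at $j=J$, since otherwise parts 1 and 2 of Lemma 9 would contradict each other. Choose $j<J$ such that it holds at $j$ and fails at $j+1$, and call $j$ the **scale** of $i$. Then
$$c(C_i\setminus X_{j+1})>4^{-j-1}/\alpha,\tag{8}$$
and part 2 of Lemma 9 gives
$$(e,e')\in\mathcal A_{ij}\ \text{ and }\ (e,v)\in\mathcal B_{ij}\qquad\text{for all edges $e,e'$ and vertices $v$ of }C_i.\tag{9}$$

### 4.6 Removing cheap junctions of cores

Put $\rho=\alpha/(kpq)$. For each demand active at the start of this step, maintain a matching $\mathcal M_i$ between entrances and exits, initially empty. Every $(a,b)\in\mathcal M_i$ will satisfy
$$f_i(a)+\operatorname{dist}_F(a,b)+g_i(b)\le\Delta_i.$$

Form an auxiliary instance from $G$, with the edges of $F$ free. For each $i$ with $|\mathcal M_i|<pq$, add new vertices $s_i^*,t_i^*$ and the demand $(s_i^*,t_i^*,\Delta_i)$. Add zero-cost arcs $s_i^*\to a$ of length $f_i(a)$ and $b\to t_i^*$ of length $g_i(b)$, for all unmatched entrances and exits where these lengths are finite.

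Run Lemma 7. If it returns a set of density at most $\beta\rho$, buy the edges of $G$ in that set. For each auxiliary demand served, add to $\mathcal M_i$ the entrance–exit pair of one feasible walk. Then rebuild the auxiliary instance and repeat. Stop when no such set is returned. At most $kpq$ pairs are added, so the total cost is at most $\beta\rho\,kpq=\beta\alpha$.

Apply Lemma 6 with $h=p$ and $h'=q$ to the matchings that reached size $pq$. Opening the resulting sets serves those demands, at cost $\tilde O(\alpha)$ by (5). For every other demand, block its matched entrances and exits. There are fewer than $(64r)^2$ of each, so these are two batches.

Let $Q$ be any nonempty set of good demands of type $(p,q)$ whose cores share a vertex. Each $i\in Q$ belongs to the last auxiliary instance, and $a_i$ and $b_i$ are unmatched. By (4), these cores extend to a junction in that instance. Its density exceeds $\rho$, since the loop stopped. All sets $X_j$ were free there, so
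$$c\Big(\bigcup_{i\in Q}C_i\setminus X_j\Big)>\rho\,|Q|\qquad\text{for every }j.\tag{10}$$

After all types have been processed, the sets $Z_i$ are final. We have blocked $O(\log^3n)$ batches per demand and spent $\tilde O(\beta\alpha)$.

## 5. Serving the good demands

In this section, $F$ is any superset of the edges bought in Section 4. The *marginal density* of $F'$ is $c(F')$ divided by the number of demands served by $F\cup F'$ but not by $F$.

### 5.1 Rounding once cores are localized

**Lemma 10.** Suppose that, for some demands not served by $F$, we are given sets $U_i\subseteq V$ of size at most $u$, where $1\le u\le n$. Suppose that $\kappa\ge1$ of these demands are good and have $V(C_i)\subseteq U_i$. Without knowing which ones they are, we can find an edge set of marginal density $\tilde O(u/\kappa)$ in polynomial time.

*Proof.* Build a digraph $G_i$ on $U_i\cup\{s^*,t^*\}$. It has the following *copies* of edges of $G$, omitting arcs of infinite length:

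- each edge inside $U_i$, with its own length;
- for each $e=(w,a)$ with $a\in U_i$, an arc $s^*\to a$ of length $\operatorname{dist}_F(s_i,w)+\ell_e$;
- for each $e=(b,w)$ with $b\in U_i$, an arc $b\to t^*$ of length $\ell_e+\operatorname{dist}_F(w,t_i)$.

Buying the originals of an $s^*$–$t^*$ path of length at most $\Delta_i$ serves $i$. By (3), each of the $\kappa$ demands has such a path consisting of copies of edges of $H$.

We use Lemma 5 afresh. Given $y\ge0$ with $c\cdot y=1$, give every copy of $e$ weight $y_e$. Apply Lemma 4 from $s^*$ for every power of two $m$ between $1/(16n^3)$ and $4n^2$. Say that $i$ *passes* at $m$ if $d(t^*)\le\Delta_i$. Let $k_m$ be the number of demands passing at $m$.

A recorded set contains at most two copies of any edge. Lemma 2 therefore gives a candidate of cost $\tilde O(1/m)$ that, together with $F$, serves all demands passing at $m$.

No demand passes at $4n^2$, because the arcs entering $t^*$ have weight at most $y(E)\le2n^2$. Let $m_i$ be the least threshold at which $i$ fails. Return to Lemma 5 the set $Z_i'$ of originals of the shortcuts at that threshold. Then $y(Z_i')\le(u+1)m_i\le2um_i$.

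At a failing threshold, every $s^*$–$t^*$ path of length at most $\Delta_i$ contains a shortcut. So $Z_i'$ meets $H$ for each of the $\kappa$ demands. Also, either $m_i=1/(16n^3)$ or $i$ passes at $m_i/2$. Hence some call satisfies
$$\kappa\le\tfrac12+4u\sum_im_i\le\tfrac34+8u\sum_m mk_m.$$
In that call, some $m$ has $mk_m=\tilde\Omega(\kappa/u)$. Its candidate has the required marginal density. Return the best candidate over all calls and thresholds. ∎

### 5.2 Localizing cores by guessing one edge

**Lemma 11.** If $F$ leaves at least $k/8$ good demands unserved, we can find an edge set of marginal density $\tilde O(\alpha/k)$ in polynomial time.

*Proof.* The algorithm tries every type $(p,q)$, scale $j$ and edge $e^*$. For each choice it computes
$$N(e)=|\{i:(e^*,e)\in\mathcal A_{ij}\}|.$$
It partitions the edges $e\notin X_{j+1}$ with $N(e)\ge1$ into classes according to $\lfloor\log c_e\rfloor$ and $\lfloor\log N(e)\rfloor$. There are at most $T=O(\log^2n)$ classes. For every class $S$, it forms
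$$U_i=\{v:(e,v)\in\mathcal B_{ij}\text{ for some }e\in S\}.$$
For every $u\in\{1,\dots,n\}$, it applies Lemma 10 to the unserved demands with $|U_i|\le u$. It returns the best set found. We show that some choice succeeds.

**Step 1: a well-spread set of demands.**

There is a set $I$ of $\kappa=\tilde\Omega(k)$ unserved good demands with the same type $(p,q)$ and scale $j$. Write $\tau=\tau_j$ and $R_i=C_i\setminus X_{j+1}\subseteq H$.

While some nonempty $S\subseteq\bigcup_{i\in I}R_i$ meets fewer than $\kappa\,c(S)/2$ of the sets $R_i$ with $i\in I$, remove the demands it meets from $I$. Here $\kappa$ stays fixed. The successive sets $S$ are disjoint subsets of $H$, so at most $\kappa/2$ demands are removed. For the remaining set $I$, put $H'=\bigcup_{i\in I}R_i$. Then
$$\text{every }S\subseteq H'\text{ meets }R_i\text{ for at least }\kappa\,c(S)/2\text{ demands }i\in I.\tag{11}$$

**Step 2: the guessed edge.**

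Choose $e^*\in H'$ lying in the largest number $\mu$ of the sets $R_i$ with $i\in I$. Let $I^*$ be the set of these $\mu$ demands. Since $c(H')\le1$, inequality (8) gives
$$\mu\ge\sum_{i\in I}c(R_i)\ge\frac{\kappa}{2}\cdot\frac{4^{-j-1}}{\alpha},\qquad\text{so}\qquad\rho\mu=\tilde\Omega(1/\tau).\tag{12}$$

Applying (11) to $\{e^*\}$ gives $\mu\ge\kappa c_{e^*}/2$. Together with (7), this yields
$$\sum_eN(e)=M_j(e^*)=\tilde O(\mu r^5/\tau).\tag{13}$$

By (9), $N(e)$ is at least the number of $i\in I^*$ with $e\in R_i$. In particular, every edge of such an $R_i$ belongs to a class.

**Step 3: a class containing much of $H'$.**

Call a class *frequent* if it meets $R_i$ for at least $\mu/(2T)$ demands $i\in I^*$. At least $\mu/2$ demands of $I^*$ have $R_i$ contained in the union of the frequent classes. Their cores share the edge $e^*$. By (10), the union of their sets $R_i$ costs more than $\rho\mu/2$. Using (12), some frequent class $S$ therefore has
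$$\sigma:=c(S\cap H')\ge\frac{\rho\mu}{2T}=\tilde\Omega(1/\tau).\tag{14}$$

Suppose $N(e)\in[\nu,2\nu)$ on $S$. Then $|S|\le M_j(e^*)/\nu$. Each edge of $S$ lies in fewer than $2\nu$ of the sets $R_i$ with $i\in I^*$. Since $S$ is frequent, $|S\cap H'|\ge\mu/(4T\nu)$. Costs within $S$ differ by at most a factor of two, so (13) gives
$$c(S)\le2\sigma\,\frac{|S|}{|S\cap H'|}\le\frac{8T\sigma M_j(e^*)}{\mu}=\tilde O(\sigma r^5/\tau).\tag{15}$$

**Step 4: many cores lie in small sets.**

For this class, (7) and (15) give
$$\sum_i|U_i|\le\sum_{e\in S}M_j'(e)=\tilde O\big(k\,c(S)\,r^4/\tau\big)=\tilde O(k\sigma r^9/\tau^2).$$

By (11), the set $S\cap H'$ meets $R_i$ for at least $\kappa\sigma/2$ demands of $I$. By (9), each of them has $V(C_i)\subseteq U_i$. By Markov's inequality, at least half of them also have $|U_i|\le u$, for some $u\in\{1,\dots,n\}$ with $u=\tilde O(r^9/\tau^2)$.

Lemma 10 and (14) now give marginal density
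$$\tilde O\Big(\frac{u}{k\sigma}\Big)=\tilde O\Big(\frac{r^9}{k\tau}\Big)\le\tilde O(\alpha/k).\qquad∎$$

*Proof of Proposition 8.* Run Section 4. Then, while $F$ serves fewer than $k/8$ demands, add the set found by Lemma 11. Stop early if no candidate serves a new demand.

Under the hypothesis of the proposition, at least $k/8$ good demands are unserved in every iteration. So the loop does not stop early, and it pays $\tilde O(\alpha/k)$ per newly served demand. Its total cost is $\tilde O(\alpha)$, in addition to the $\tilde O(\beta\alpha)$ spent in Section 4. ∎

## 6. Junctions with arbitrary lengths

It remains to prove Lemma 7. We combine height reduction [Zel97, HRZ01], the density LP of [CEGS11], and the median argument of [CDKL20]. Using stored walks in place of a graph layered by length removes the restriction on lengths.

We use the following theorem of Garg, Konjevod and Ravi [GKR00]. Consider a rooted tree with edge costs, with $n^{O(1)}$ nodes and $n^{O(1)}$ groups of nodes. Suppose capacities $y$ support a unit flow from the root to each group separately. Then a randomized polynomial-time algorithm finds, with constant probability, a rooted subtree meeting every group, of cost $O(\log^2n)\operatorname{cost}(y)$.

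*Proof of Lemma 7.* Fix a constant integer $h>4/\varepsilon$ and let $b=\lceil n^{2/h}\rceil$. Consider a minimum-density junction with demand set $Q$, cost $C$ and common vertex $z$. The algorithm tries all choices of $z$.

**Height reduction.** Inside the junction, take a shortest-path arborescence from $z$ to the sinks of $Q$. List the distinct sinks in depth-first order. Recursively split this list into at most $b$ intervals at a time, reaching singletons within $h$ levels.

For each interval $I$, let $v_I$ be the lowest common ancestor of its sinks. Using paths of the arborescence, connect $z$ to the vertex of the top interval, and connect each $v_I$ to the vertices of its child intervals.

An edge on a path from $v_I$ to a child's vertex has some, but not all, of the sinks of $I$ below it. The sinks below an edge form an interval, so this happens for at most two intervals $I$ per level. The connecting paths thus have total cost at most $(2hb+1)C$. For each sink, at most $h+1$ of them concatenate to its path in the arborescence.

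Compute stored walks for $L=0$ and for all powers of two from $1/(2n^2)$ up to twice the total edge cost. Each connecting path can be replaced by a stored walk that is no longer and costs at most four times as much.

Let $T^+$ be the tree whose nodes are sequences of at most $h+1$ consecutive stored walks starting at $z$. A tree edge appends one walk and has that walk's cost. Define $T^-$ symmetrically for sequences ending at $z$. Both trees have size $n^{O(h)}$.

Call $(\pi,\pi')\in T^-\times T^+$ *admissible* for $i$ if $\pi$ starts at $s_i$, $\pi'$ ends at $t_i$, and $\ell(\pi)+\ell(\pi')\le\Delta_i$. Applying the construction above to both sources and sinks gives two rooted subtrees of total cost $O(hbC)$. They contain an admissible pair for every $i\in Q$.

**The LP.** Use a variable $w_{i,\pi,\pi'}\ge0$ for each admissible pair of each demand, and require these variables to sum to 1. For each tree edge $e$ and demand $i$, require $y_e$ to be at least the sum of those $w_{i,\pi,\pi'}$ for which $\pi$ or $\pi'$ lies below $e$. Minimize $\operatorname{cost}(y)$. The two subtrees, scaled by $1/|Q|$, show that the optimum is $O(hbC/|Q|)$.

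**Rounding.** Let $w_i$ be the total mass of demand $i$, and order the demands so that $w_1\ge w_2\ge\cdots$. Since the masses sum to 1, some $j$ has $jw_j=\Omega(1/\log n)$.

For each $i\le j$, let $\lambda_i$ be a weighted median of $\ell(\pi)$ over its admissible pairs. Define two groups:

- the nodes of $T^-$ starting at $s_i$ with length at most $\lambda_i$;
- the nodes of $T^+$ ending at $t_i$ with length at most $\Delta_i-\lambda_i$.

The first group receives mass at least $w_i/2$. So does the second, because pairs with $\ell(\pi)\ge\lambda_i$ have mass at least $w_i/2$. Hence $2y/w_j$ supports a unit flow to every group.

Apply [GKR00] in both trees, and take the union of the corresponding stored walks. Reaching both groups of a demand serves it. The result therefore has density at most
$$O(\log^2n)\,\frac{\operatorname{cost}(y)}{jw_j}=O(hb\log^3n)\,\frac{C}{|Q|}=O(n^{\varepsilon/2})\,\frac C{|Q|}.$$
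Repeating and keeping the best result reduces the failure probability to $2^{-n}$. ∎

This completes the proof of Theorem 1.
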